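# All gaps are open for generic limit-periodic Schrödinger operators on $\mathbb Z^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a spectral gap can be opened at any energy of any periodic Schrödinger operator on $\mathbb Z^2$ by an arbitrarily small periodic change of the potential. We deduce that, over every free $\mathbb Z^2$-odometer, a generic continuous sampling function has all gaps allowed by gap labelling open, and its spectrum is a Cantor set of Hausdorff dimension zero. For these actions, this answers two questions that Damanik and Li list as wide open in dimension greater than one.

## 1. Introduction

For a bounded potential $V:\mathbb Z^2\to\mathbb R$, let
$$(H_Vu)(x)=\sum_{|y-x|=1}u(y)+V(x)u(x),\qquad u\in\ell^2(\mathbb Z^2).$$
Potentials carry the supremum norm. A potential is *periodic* if it is invariant under a subgroup of finite index.

Let $\Gamma_1\supset\Gamma_2\supset\cdots$ be finite-index subgroups of $\mathbb Z^2$ with trivial intersection. Translation on $\Omega=\varprojlim\mathbb Z^2/\Gamma_n$ is a free, strictly ergodic action, called a *free odometer*. A function $f\in C(\Omega,\mathbb R)$ defines operators $H_{f,\omega}$ with potentials $x\mapsto f(\omega+x)$. They have a common spectrum $\Sigma_f$. On each gap, the integrated density of states (IDS) takes a value, the *label*, in
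$$\mathcal L=\bigcup_n\ [\mathbb Z^2:\Gamma_n]^{-1}\,\mathbb Z .$$
This follows by periodic approximation. The group $\mathcal L$ is the $K$-theoretic label group of the action.

**Theorem 1.** *For every free $\mathbb Z^2$-odometer there is a dense $G_\delta$ set of $f\in C(\Omega,\mathbb R)$ such that:*

1. *every $\ell\in\mathcal L\cap(0,1)$ is the label of an open gap of $\Sigma_f$;*
2. *$\Sigma_f$ is a Cantor set of lower box dimension zero, hence of Hausdorff dimension zero and Lebesgue measure zero;*
3. *$H_{f,\omega}$ has purely singular continuous spectrum for almost every $\omega$.*

For $\Gamma_n=n!\,\mathbb Z^2$, the space $C(\Omega,\mathbb R)$ is the space of all limit-periodic potentials. Thus a generic limit-periodic operator on $\mathbb Z^2$ has zero-measure Cantor spectrum, with an open gap for every rational label in $(0,1)$.

The main step concerns periodic operators.

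**Theorem 2.** *For every periodic $V$ on $\mathbb Z^2$, every $E\in\mathbb R$ and every $\varepsilon>0$, there is a periodic $W$ with $\|W\|<\varepsilon$ and $E\notin\sigma(H_{V+W})$.*

### Previous results

Damanik and Li [DL] ask whether each allowed label is attained (their Q2) and whether it is attained densely (their Q3). In dimension one, generic opening of all gaps is due to Avila, Bochi and Damanik [ABD], and [DL] extends it to Jacobi and CMV matrices. Generic zero-measure spectrum for limit-periodic operators on $\mathbb Z$ is due to Avila [A]; see also Damanik and Gan [DG].

In higher dimensions, results of Bethe–Sommerfeld type point the other way. A small potential of *fixed* period opens no gap except possibly at $E=0$ [EF, HJ]. There are rapidly convergent limit-periodic potentials whose spectrum is an interval [Kr] or, on $\mathbb R^2$, contains a half-line [KL].

Cantor spectrum in higher dimensions was known for special families:

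- separable potentials, by Damanik, Fillman and Gorodetski [DFG] and by Helffer, Liu, Qu and Zhou [HLQZ];
- examples at large coupling, by Pöschel [P];
- generic discontinuous monotone quasiperiodic potentials at large coupling and Diophantine frequency, by Kachkovskiy, Parnovski and Shterenberg [KPS], who also prove that all gaps are open there.

To my knowledge, Theorem 1 is the first gap-opening theorem for multidimensional Schrödinger operators that is global in the sense of [DL]: it holds in the whole space of continuous sampling functions. It answers Q2 and Q3 positively for all free $\mathbb Z^2$-odometers. General $\mathbb Z^2$-actions and dimensions $d\ge3$ are not settled here.

Freeness cannot be dropped. If $\Gamma_n=2^n\mathbb Z\times\mathbb Z$, then $\Sigma_f$ is a one-dimensional spectrum plus $[-2,2]$, and this is an interval whenever $\|f\|\le1$.

### Outline

To prove Theorem 2, we first pass to a large horizontal period $N$ and flatten the Fermi curve into finitely many parallel lines, up to an error $e^{-cN}$. We then remove all nontrivial three-term arithmetic progressions among these lines, with a margin $N^{-C}$. Each line can now be coupled to its time reverse without resonant coupling to any other line. This opens a gap of size $N^{-C}$, which exceeds the error.

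To prove Theorem 1, we use the resulting gapped potentials to build an insulating grid for every energy at once.

The flattening adapts Avila's concatenation argument [A]. The Noetherian argument in Section 3 is akin to the one used by Avila and Damanik [AD] for their malleable potentials. Section 4 uses collisions of Floquet multipliers of opposite Krein signature. The final coupling is Peierls' mechanism.

## 2. Preliminaries

Write $x=(m,n)$. If $U$ is $p$-periodic in $n$, let $H_U(\theta)$ be $H_U$ acting on functions with
$$u(m,n+p)=e^{i\theta}u(m,n).\tag{2.1}$$
It is an operator on $\ell^2(\mathbb Z\times\{1,\dots,p\})$. If $U$ is also $N$-periodic in $m$, we call it $(N,p)$-periodic. Imposing in addition $u(m+N,n)=e^{ik}u(m,n)$ gives a Hermitian matrix $h_U(k,\theta)$ on $\mathbb C^F$, where $F=\{1,\dots,N\}\times\{1,\dots,p\}$. The operator $H_U$ is the direct integral of these matrices.

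Say that $U$ is *$(E,\eta)$-gapped on $S$* if
$$\|(H_U-E)u\|\ge\eta\|u\|\quad\text{for all $u$ supported in }S.$$
If no set is named, $S=\mathbb Z^2$. The property depends only on $U|_S$. Changing $U$ or $E$ by $t$ reduces $\eta$ by at most $t$.

**Lemma 2.1.** *Given $\eta>0$, there are $R,c,C>0$ with the following properties.*

*(a) If $U$ is $(E,\eta)$-gapped on $S\cap Q$ for every square $Q$ of side $R$, then it is $(E,\eta/2)$-gapped on $S$.*

*(b) If $U$ is $(E,\eta)$-gapped on the $r$-neighbourhood of $Y$, then for all $u\in\ell^2$,*
$$\|1_Yu\|\le C\|(H_U-E)u\|+Ce^{-cr}\|u\|.$$
*Part (b) also holds for the Floquet fibres.*

*Proof.* (a) Take $O(1/R)$-Lipschitz functions $\chi_j$, supported in squares of side $R$, with bounded overlap and $\sum\chi_j^2=1$. Applying the hypothesis to each $\chi_ju$ and summing squares gives
$$\eta\|u\|\le\|(H_U-E)u\|+O(1/R)\|u\|.$$

(b) Put $\chi(x)=(e^{-c\,\mathrm{dist}(x,Y)}-e^{-cr})_+$ with $c\le1$. Neighbouring sites satisfy $|\chi(x)-\chi(y)|\le2c(\chi(y)+e^{-cr})$. Hence
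$$\eta\|\chi u\|\le\|(H_U-E)u\|+8c\big(\|\chi u\|+e^{-cr}\|u\|\big).$$
Take $c\le\eta/16$ and use $1_Y\le\chi+e^{-cr}$. ∎

We use three further tools.

- **Minami's estimate** ([M]; see [GV, BHS] for the complex case). Add independent variables with densities at most $\varrho$ to the diagonal of a Hermitian $D\times D$ matrix. The probability that an interval $I$ contains two or more eigenvalues, counted with multiplicity, is at most $C(\varrho D|I|)^2$, with $C$ absolute.
- **Łojasiewicz's inequality** [BCR, Corollary 2.6.7]. If $\phi,\psi$ are continuous semialgebraic functions on a compact semialgebraic set and $\phi^{-1}(0)\subset\psi^{-1}(0)$, then $|\phi|\ge c|\psi|^C$ for some $c,C>0$.
- **Analytic perturbation theory** [Ka]. Isolated eigenvalues of finite multiplicity of an analytic self-adjoint family $h(k)$ form analytic branches. Their slopes are the eigenvalues of the compression of $h'(k)$ to the eigenspace.

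## 3. Generic blocks

Fix $p\ge3$. A *block* of length $r$ is a real potential $A$ on $\{1,\dots,r\}\times\mathbb Z$ that is $p$-periodic in $n$. Thus $A\in\mathbb R^{pr}$.

A *$\theta$-solution* is a function on columns $0,\dots,r+1$ that satisfies (2.1) and solves $H_Au=0$ on columns $1,\dots,r$. It is determined by its values on any two consecutive columns. Write $\hat u\in\mathbb C^{2p}$ for its Cauchy data on columns $0,1$.

Call $A$ *good* if the following two conditions hold.

- **(G1)** For each $\theta$, any two nonzero $\theta$-solutions are both nonzero at some common site.
- **(G2)** Let $u_j$ be $\theta_j$-solutions for $j=1,2,3$, not all zero, with the numbers $\cos\theta_j$ distinct. Then $\sum_js_j|u_j|^2\not\equiv0$ for all signs $s_j=\pm1$.

**Lemma 3.1.** *Let $V$ be $p$-periodic in $n$, and let $\varepsilon>0$. For some $r$ there is a closed cube $\mathcal A\subset\mathbb R^{pr}$ of positive radius consisting of good blocks, all within $\varepsilon$ of the first $r$ columns of $V$. There are $c,C>0$ such that, for all $A\in\mathcal A$, all $\theta_j$-solutions $u_j$ and all signs $s_j$,*
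$$\max_x\Big|\sum_{j=1}^3s_j|u_j(x)|^2\Big|\ \ge\ c\prod_{i<j}|\cos\theta_i-\cos\theta_j|^{C}\ \sum_{j=1}^3|\hat u_j|^2 .\tag{3.1}$$

*Proof.* A *datum* is a choice of the phases $e^{i\theta}$, Cauchy data and signs appearing in (G1) or in (G2). The data form a real algebraic set. A datum is *admissible* if it satisfies the hypotheses of the corresponding condition.

For a block $A$, let $Z(A)$ be the set of data for which the relevant expression, $uu'$ or $\sum s_j|u_j|^2$, vanishes at every site. This set is algebraic, and it can only shrink when columns are appended to $A$. The block is good exactly when $Z(A)$ contains no admissible datum.

*Claim: for each admissible $z$, some extension $A'$ of $A$ has $z\notin Z(A')$.*

For (G1), regard the values of a nonzero solution $u$ as polynomials in the new entries. Some value in column $r+1$ or $r+2$ is a nonzero polynomial. If $t=A'(m,n)$ is a new entry, the equation and $p\ge3$ give
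$$\partial_tu(m+1,n)=-u(m,n),\qquad \partial_tu(m+2,n+1)=u(m,n).$$
By induction, all values in all sufficiently late columns are nonzero polynomials. The same is then true for the product of two nonzero solutions.

For (G2), extend by the constant $-5$. On the new columns,
$$u_j(m,n)=\sum_{\kappa:\ e^{ip\kappa}=e^{i\theta_j}}e^{i\kappa n}\big(\alpha_\kappa\mu_\kappa^m+\beta_\kappa\mu_\kappa^{-m}\big),\qquad \mu_\kappa+\mu_\kappa^{-1}=5-2\cos\kappa,\quad\mu_\kappa>1 .$$
So $p^{-1}\sum_{n=1}^p|u_j(m,n)|^2$ equals a constant plus
$$\sum_\kappa\big(|\alpha_\kappa|^2\mu_\kappa^{2m}+|\beta_\kappa|^2\mu_\kappa^{-2m}\big).$$
The number $\mu_\kappa$ determines $\cos p\kappa=\cos\theta_j$, so different $j$ contribute different exponentials. If $\sum s_j|u_j|^2$ vanished for all $m$, all $\alpha_\kappa$ and $\beta_\kappa$ would vanish. This proves the claim.

The extensions of a given length that exclude $z$ form the complement of an algebraic set, which is a proper subset by the claim. We can therefore choose the extension within $\varepsilon/2$ of $V$, keeping all entries algebraically independent over $\mathbb Q$.

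Start from one such column and repeat while the block is not good. The sets $Z(A)$ strictly decrease, so by Hilbert's basis theorem the process stops at a good block $A$.

By quantifier elimination, the set of good blocks of this length is described by sign conditions on finitely many nonzero polynomials with rational coefficients. None of them vanishes at $A$. So a small cube around $A$ consists of good blocks. Finally, (3.1) is Łojasiewicz's inequality on the compact set where $A\in\mathcal A$ and $\sum|\hat u_j|^2=1$. ∎

## 4. Opening gaps in one periodic direction

**Lemma 4.1.** *Let $K$ be a finite-dimensional space of complex functions on a set $X$, and let $B$ be a nondegenerate indefinite Hermitian form on $K$. Assume one of the following.*

*(a) No two nonzero elements of $K$ have disjoint supports.*

*(b) $K$ is closed under conjugation, and $B(\bar u,\bar v)=-\overline{B(u,v)}$.*

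*Then there is a finitely supported $w:X\to\mathbb R$ such that $\det(\kappa B+w_K)$ has a nonreal root $\kappa$. Here $w_K(u,v)=\sum_xw_x\overline{u(x)}v(x)$.*

*Proof.* Define $e_x\in K$ by $B(e_x,u)=u(x)$ for all $u\in K$. These vectors span $K$, so the Hermitian matrix $b_{xy}=B(e_x,e_y)=e_y(x)$ is indefinite. The nonzero roots $\kappa$ are the negatives of the nonzero eigenvalues of $(w_xb_{xy})$.

Suppose these eigenvalues are real for every $w$. Taking $w$ supported on $\{x,y\}$ shows that the discriminant
$$(w_xb_{xx}-w_yb_{yy})^2+4w_xw_y|b_{xy}|^2$$
is always nonnegative. This is equivalent to
$$b_{xy}=0\quad\text{or}\quad|b_{xy}|^2\le b_{xx}b_{yy}.\tag{4.1}$$

We show that some diagonal entry of $b$ is negative. Otherwise, take a minimal finite set $S$ whose principal submatrix $b_S$ is not positive semidefinite. Then $|S|\ge2$ and $\det b_S<0$. Fix $x\in S$. The matrix $b_{S\setminus\{x\}}$ is positive semidefinite of rank at least $|S|-2$, so $\det b_{S\setminus\{x,y\}}>0$ for some $y\in S\setminus\{x\}$. For $g=b_S^{-1}$, Jacobi's formula for minors gives
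$$g_{xx}\le0,\qquad g_{yy}\le0,\qquad g_{xx}g_{yy}-|g_{xy}|^2<0 .$$
But $wg=(b_Sw^{-1})^{-1}$ has real spectrum for every invertible real diagonal $w$, and by continuity for every real diagonal $w$. So $g$ satisfies (4.1), which is a contradiction.

The same argument applies to $-b$. Hence $b_{xx}>0>b_{yy}$ for some $x,y$. By (4.1), $e_x$ is supported where the diagonal of $b$ is positive, and $e_y$ where it is negative. This contradicts (a). Under (b) we have $\bar e_x=-e_x$, so the real number $b_{xx}=e_x(x)$ is zero, again a contradiction. ∎

**Lemma 4.2.**

*(a) Let $V$ be $(P,p)$-periodic, with its first $r$ columns in the interior of the set of good blocks. For each $\theta$ there are arbitrarily small periodic $W$, with period $p$ in $n$, such that $H_{V+W}(\theta)$ is invertible.*

*(b) Let $U_\pm$ be periodic, with $E\notin\sigma(H_{U_\pm})$. Let $U$ equal $U_-$ on one side of a vertical or horizontal line and $U_+$ on the other. There are arbitrarily small $W$, periodic along the line and supported within a bounded distance of it, such that $E\notin\sigma(H_{U+W})$.*

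*Proof.* In (a), take the Floquet decomposition of $H_V(\theta)$ in $m$. In (b), assume $E=0$ and that the line is vertical, and decompose in $n$. For now we ignore the support condition in (b).

In both cases we obtain an analytic self-adjoint family $h(k)$ whose essential spectrum stays away from $0$. In (a) the fibres are matrices. In (b), the direct sum of $h(k)$ and the fibre with $U_\pm$ interchanged is a finite-rank perturbation of the direct sum of the fibres for $U_+$ and $U_-$.

Fix a small open ball of perturbations in which this remains true and, in (a), the block remains good. We allow any period in the Floquet direction.

Call a perturbation *regular* if every eigenvalue branch has nonzero slope wherever it vanishes. By Sard's theorem, any perturbation becomes regular after adding a suitable arbitrarily small constant. For a regular perturbation,
$$\nu=\sum_{k\in\mathbb R/2\pi\mathbb Z}\dim\ker h(k)$$
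is finite. Regularity and $\nu$ are unchanged by adding a small constant or by passing to a multiple of the period. Choose a regular perturbation in the ball with minimal $\nu$, and suppose $\nu>0$.

*Producing a collision.* In (a), the number of negative eigenvalues is periodic in $k$. So some branch crosses zero upwards at a point $k_+$, and some branch crosses downwards at a point $k_-$. Adding a constant moves these points in opposite directions, so we can arrange $k_+-k_-\in2\pi\mathbb Q$. After enlarging the period, both crossings occur at one point $k_0$. The form $B$ of $h'(k_0)$ on $K=\ker h(k_0)$ is nondegenerate and indefinite. By (G1), hypothesis (a) of Lemma 4.1 holds.

In (b), move one crossing into $2\pi\mathbb Q$, and enlarge the period so that it occurs at $k_0=0$. Since $\overline{h(k)}=h(-k)$, the operator $h(0)$ is real and $h'(0)$ is purely imaginary. So $B$ is nondegenerate and indefinite, and hypothesis (b) holds.

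*Reducing $\nu$.* Take $w$ from Lemma 4.1 and extend it periodically. Let $k_1$ be any crossing, with kernel $K_1$ and form $B_1$. The Schur complement of $h(k)+sw+t$ onto $K_1$ is analytic and equals
$$(k-k_1)B_1+sw_{K_1}+t+O(|k-k_1|^2+s^2+t^2).$$
By Rouché's theorem, for small $s,t$ its determinant has exactly $\dim K_1$ complex zeros near $k_1$. The dimension of the kernel at a zero is at most the order of that zero. There is no kernel for real $k$ away from the old crossings.

For $k_1=k_0$ and $t=0$, the zeros are $k_0+s\kappa+o(s)$, where $\det(\kappa B+w_K)=0$. So for small $s\ne0$ one of them is nonreal, and it stays nonreal for small $t$. Choosing $t$ to restore regularity gives a smaller $\nu$, a contradiction. Thus $\nu=0$, and the perturbed operator is invertible.

It remains to localize $W$ in (b). We may assume $\|W\|<\frac12\mathrm{dist}(0,\sigma(H_{U_\pm}))$. Replace $W$ by $W1_{|m|\le M}$. For large $M$, every square of side $R$ lies in $\{|m|\le M\}$ or on one side of the line. On each such square the potential is gapped, with a constant independent of $M$ and $R$. Lemma 2.1(a) completes the proof. ∎

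## 5. Proof of Theorem 2

We may assume that $E=0$ and that $V$ is $(p,p)$-periodic with $p\ge3$. By Lemma 3.1, after a small change, $V$ is $(P,p)$-periodic for some $P\ge r$ and its first $r$ columns form the centre of $\mathcal A$. Decrease $\varepsilon$ below the radius of $\mathcal A$.

Below, $N$ is a large multiple of $P$ and $D=Np$. All constants are independent of $N$. A positive number is *moderate* if it is at least $N^{-C}$ for some such constant $C$.

### Step 1. Flattening the bands

By Lemma 4.2(a) and compactness of the circle, there are $\eta>0$ and potentials $W_1,\dots,W_I$ of norm less than $\varepsilon/2$ such that, for each $\theta$, some $i$ satisfies
$$\mathrm{dist}\big(0,\sigma(H_{V+W_i}(\theta))\big)\ge\eta .$$
Divide $\{1,\dots,N\}$ into $I$ intervals of nearly equal length. Let $U_0=V+W_i$ on the columns of the $i$-th interval, and extend $N$-periodically. Put $\varsigma=\min(\varepsilon,\eta)/4$.

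Every $(N,p)$-periodic $U$ with $\|U-U_0\|\le\varsigma$ has the following property.

**(F)** *For all $k,k',\theta$ there is a diagonal unitary $T$ such that*
$$\|(h_U(k',\theta)-\lambda)Tu\|\le e^{-cN}$$
*whenever $h_U(k,\theta)u=\lambda u$, $\|u\|=1$ and $|\lambda|\le\eta/4$.*

Indeed, choose $i$ for $\theta$ as above. By Lemma 2.1(b), $u$ is exponentially small on the two middle columns of the $i$-th interval. A diagonal gauge transformation makes $h_U(k',\theta)$ agree with $h_U(k,\theta)$ except on the bonds between those columns.

### Step 2. Making the crossings simple and transversal

Write $h(\theta)=h_U(0,\theta)$ for the current potential $U$. Then $\overline{h(\theta)}=h(-\theta)$ and $\|h'\|,\|h''\|\le1$. Put
$$a=N^{-3},\qquad v=N^{-7},\qquad\delta=N^{-11}.$$

Add to $U_0$ independent variables uniform on $[-\varsigma/2,\varsigma/2]$, one for each site of $F$. Apply Minami's estimate to $[-6a,6a]$ at each point of an $a$-net of the circle. The total failure probability is $O(a^{-1}D^2a^2)=O(1/N)$. So we can fix a realization for which every $h(\theta)$ has at most one eigenvalue in $[-5a,5a]$. Call it $\lambda(\theta)$ where it exists. It is even in $\theta$ and satisfies $|\lambda'|\le1$. Where $|\lambda|\le4a$, we also have $|\lambda''|\le C/a$.

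Consider the values $\lambda(\theta)\in[-2a,2a]$ taken at points where $|\lambda'(\theta)|\le2v$. On an arc of length $v$ containing such a point, $\lambda$ varies by $O(v^2/a)=O(\delta)$. So the $2\delta$-neighbourhood of these values has measure $O(\delta/v)=o(a)$. Subtract from the potential a constant in $[-a,a]$ outside that neighbourhood, and call the result $U_1$.

A perturbation $w\in\mathbb R^F$ with $\|w\|_\infty\le N^{-20}$ changes $\lambda$ by at most $N^{-20}$. Where $|\lambda|\le a$, it changes $\lambda'$ by $O(N^{-20}/a)$. Hence every such $U_1+w$ satisfies:

**(S)** *Each $h(\theta)$ has at most one eigenvalue $\lambda(\theta)$ in $[-3a,3a]$. If $|\lambda(\theta)|\le\delta$, then $v\le|\lambda'(\theta)|\le1$.*

By (S), the zeros of $\lambda$ are $\delta$-separated. Also, every $\theta$ with $|\lambda(\theta)|\le\delta$ lies within $|\lambda(\theta)|/v$ of a zero. By evenness, $0$ and $\pi$ are not zeros. List the zeros as
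$$\theta_j,\quad j\in\{\pm1,\dots,\pm J\},\qquad\theta_{-j}=-\theta_j,\qquad J\le\pi/\delta .$$
If $J=0$, then (S) and (F) already give invertibility. So assume $J\ge1$.

The zeros for $U_1+w$ and for $U_1$ lie within $N^{-13}$ of each other, and thus correspond bijectively. By the implicit function theorem, each $\theta_j(w)$ is smooth on the cube $\|w\|_\infty\le N^{-20}$, with second partial derivatives $O(a^{-1}v^{-3})$. If $u_j$ is a unit vector in $\ker h(\theta_j)$, then
$$\frac{\partial\theta_j}{\partial w_x}=-\frac{|u_j(x)|^2}{\lambda'(\theta_j)}.\tag{5.1}$$

### Step 3. Removing arithmetic progressions

We claim that, for some $w$ in this cube and some moderate $\beta$,
$$\mathrm{dist}(\theta_i+\theta_j-2\theta_l,\ 2\pi\mathbb Z)\ge\beta\qquad\text{unless }i=j=l.\tag{5.2}$$
Here $i,j,l$ range over $\{\pm1,\dots,\pm J\}$.

Each expression in (5.2) has the form $\Phi(w)=\sum_{j=1}^Jc_j\theta_j(w)$, where the integer vector $(c_j)$ has one, two or three nonzero entries. By (5.1),
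$$\partial_{w_x}\Phi(0)=\sum_js_j|\tilde u_j(x)|^2,\qquad\tilde u_j=|c_j/\lambda'(\theta_j)|^{1/2}u_j,$$
for suitable signs $s_j$. Each nonzero $\tilde u_j$ has norm at least $1$ and extends to a solution on $\mathbb Z^2$.

The potential $U_1$ contains a block of $\mathcal A$ once every $P$ columns, and transfer matrices across $P$ columns are uniformly bounded. Therefore, at the start of one of these blocks, the squared norms of the Cauchy data of the $\tilde u_j$ sum to at least $c/N$.

Separation of the zeros gives $|\cos\theta_i-\cos\theta_j|\ge c\delta^2$ for $1\le i<j\le J$. Now apply (3.1). If fewer than three terms occur, add zero solutions at well-separated angles. We conclude that $\gamma_\Phi=|\partial_{w_x}\Phi(0)|$ is moderate for some $x$, uniformly in $\Phi$.

By the bound on second derivatives, there is a moderate $r_0\le N^{-20}$ such that, for every $\Phi$, this derivative has modulus at least $\gamma_\Phi/2$ on $[-r_0,r_0]^F$. The oscillation of $\Phi$ there is less than $1$. For $w$ uniform in this cube, integration in $w_x$ gives
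$$\mathbb P\big(\mathrm{dist}(\Phi(w),2\pi\mathbb Z)<\beta\big)\le\frac{C\beta}{\gamma_\Phi r_0}.$$
There are at most $(2J)^3$ expressions, so a union bound proves the claim.

Fix such a $w$ and put $U=U_1+w$. From now on, $h,\lambda,\theta_j,u_j$ refer to $U$.

### Step 4. Coupling each crossing to its time reverse

Put $\rho=\min(\beta/10,N^{-12})$ and $\gamma=v\rho/4$. Both are moderate. Choose $\theta_l^*\in2\pi\mathbb Q$ within $e^{-N}$ of $\theta_l$, with $\theta^*_{-l}=-\theta^*_l$. The arcs
$$\mathcal I_l=\theta_l^*+[-\rho,\rho]$$
are disjoint. Choose $x_l=x_{-l}\in F$ with $|u_l(x_l)|^2\ge1/D$. This is possible because we may take $u_{-l}=\bar u_l$.

Properties (S) and (F) give the following, uniformly in $k$.

- If $\theta\notin\bigcup_l\mathcal I_l$, then $h_U(k,\theta)$ has no eigenvalue in $(-\gamma,\gamma)$.
- If $\theta\in\mathcal I_l$, then $h_U(k,\theta)$ has exactly one eigenvalue $\lambda(k,\theta)$ in $[-a,a]$. It satisfies $|\lambda(k,\theta)-\lambda(\theta)|\le e^{-cN}$, and its unit eigenvector $u_{k,\theta}$ satisfies
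$$|u_{k,\theta}(x_l)|\ge\tfrac12D^{-1/2}.\tag{5.3}$$

To see (5.3), note that $\|h(\theta)u_l\|\le2\rho$. So, up to phases, $u_{0,\theta}$ is within $O(\rho/a)$ of $u_l$. By (F), $u_{k,\theta}$ is likewise within $O(\rho/a)$ of $Tu_{0,\theta}$. The matrix $T$ preserves the moduli of entries, and $\rho/a=o(D^{-1/2})$.

Let $\Pi$ be the direct integral of the projections onto $u_{k,\theta}$, over all $k$ and all $\theta\in\bigcup_l\mathcal I_l$. It commutes with $H_U$, and $|H_U|\ge\gamma$ on $\ker\Pi$.

Define a real periodic potential $Y$, with $\|Y\|\le2J$, by
$$Y\big(x+(sN,tp)\big)=\sum_{l=1}^J2\cos(2\theta_l^*t)\,1_{x=x_l},\qquad x\in F,\quad s,t\in\mathbb Z .$$
In the Floquet representation, $Y$ is a sum of terms indexed by $l\in\{\pm1,\dots,\pm J\}$. The $l$-th term preserves $k$, shifts $\theta$ by $2\theta_l^*$, and projects onto the site $x_l$.

If this shift takes a point of $\mathcal I_{-i}$ into $\mathcal I_j$, then (5.2) forces $i=j=l$. Hence, for $\tau>0$, the operator $\Pi H_{U+\tau Y}\Pi$ is a direct integral of the matrices
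$$\begin{pmatrix}\lambda(k,\theta_l^*+t)&z\\ \bar z&\lambda(k,-\theta_l^*+t)\end{pmatrix},\qquad 1\le l\le J,\quad|t|\le\rho .$$
By (5.3), $|z|\ge\tau/(4D)$.

Up to exponentially small errors, the diagonal entries are $\lambda(\theta_l+t)$ and $\lambda(\theta_l-t)$. By (S), these have opposite signs and moduli between $v|t|$ and $|t|$. With these entries, the smaller singular value equals the modulus of the determinant divided by the norm. It is therefore at least
$$\frac{v^2t^2+|z|^2}{|t|+|z|}\ \ge\ \frac{v|z|}2\ \ge\ \frac{v\tau}{8D}.$$

Take $\tau=v\gamma/(200DJ^2)$. This is moderate, so the exponential errors are negligible. For large $N$, the compression of $H_{U+\tau Y}$ to $\operatorname{Ran}\Pi$ is bounded below in modulus by $v\tau/(10D)$.

The compression to $\ker\Pi$ has an inverse of norm at most $2/\gamma$. Its contribution to the Schur complement has norm at most
$$(2J\tau)^2\cdot\frac2\gamma=\frac{v\tau}{25D}.$$
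So $H_{U+\tau Y}$ is invertible. Finally, $U+\tau Y$ is periodic, and it lies within $\varepsilon$ of $V$ for large $N$. ∎

## 6. Insulating grids for all energies

Theorem 2 treats one energy, and gives no control of the new period or of the label. The next proposition supplies what is missing.

Given a partition of $\mathbb Z^2$ into *cells*, let $H_U^\circ$ be $H_U$ with all bonds between different cells deleted.

**Proposition 6.1.** *Let $V$ be periodic, let $0<\varepsilon<1$, and put $\mathcal K=[-\|V\|-5,\|V\|+5]$. There are $\eta,c,C>0$ such that the following holds for all large $L$.*

*Let $\Gamma$ be any lattice of periods of $V$ with no nonzero vector shorter than $L$. Then there is a $\Gamma$-periodic $U$ with $\|U-V\|<\varepsilon$ and, for each $E\in\mathcal K$, a $\Gamma$-invariant partition into cells of diameter at most $4L$, such that:*

*(a) whenever $\|U'-U\|\le\eta$,*
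$$(H^\circ_{U'}-E)^2\le C(H_{U'}-E)^2+e^{-cL};\tag{6.1}$$

*(b) the operators $H_U^\circ$, for all these partitions together, have at most $L^C$ distinct eigenvalues.*

*Proof.* **Materials and seams.** Apply Theorem 2 twice. For any $E,E'\in\mathcal K$, this gives a periodic potential at distance less than $\varepsilon/2$ from $V$ whose spectrum avoids both energies.

By compactness of $\mathcal K^2$, there are $\eta_0>0$ and finitely many such potentials, called *materials*, such that for each pair $E,E'$ some material is both $(E,\eta_0)$-gapped and $(E',\eta_0)$-gapped. Include all their translates by periods of $V$. The collection remains finite.

Suppose two materials are $(E,\eta_0)$-gapped and meet along a vertical or horizontal line. Lemma 4.2(b) gives a correction of norm less than $\varepsilon/2$, called a *seam*, after which $E$ is not in the spectrum. Call the corrected potential a *model*, and count the materials as models too.

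Modulo a common period of the materials, the line has finitely many positions. By compactness in $E$, finitely many models suffice up to translation. So the seams have uniformly bounded width, and the models used are $(E,\eta_1)$-gapped for a uniform $\eta_1\in(0,\eta_0]$.

Let $E_1,\dots,E_I\in\mathcal K$ be an $\eta_1/4$-dense set. Nothing so far depends on $L$ or $\Gamma$.

**The grids.** A reduced basis of $\Gamma$ has angle in $[\pi/3,2\pi/3]$. Dividing its vectors by positive integers gives $g_1,g_2\in\mathbb R^2$ with lengths in $[L,2L]$. Define the $\Gamma$-invariant grids
$$G_i=\tfrac iI(g_1+g_2)+\big((\mathbb Zg_1+\mathbb Rg_2)\cup(\mathbb Rg_1+\mathbb Zg_2)\big),\qquad1\le i\le I .$$
Each crossing point of $\bigcup_iG_i$ lies on exactly two lines. Distinct crossing points are at least $L/I$ apart.

Choose $\mu\in\{1,2,3\}$ such that $g_1$ and $g_2$ make angles of at least $4^\circ$ with the lines of slope $\pm\mu$. This is possible because each vector excludes at most one value. Put $s=L/(100I)$. Centre at each crossing point an axis-parallel rectangle with horizontal half-side $s$ and vertical half-side $\mu s$.

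Call the grid segments between adjacent rectangles *links*. Distinct links are at least $s$ apart. By the choice of $\mu$, their endpoints are at least $c_1s$ from the corners of the rectangles, for an absolute $c_1\in(0,1)$.

Define $U$ as follows.

1. On a rectangle centred where a line of $G_i$ crosses a line of $G_j$ (possibly $i=j$), use a material that is $\eta_0$-gapped at both $E_i$ and $E_j$.
2. Outside the rectangles and within $s/3$ of a link of $G_i$, use one material that is $\eta_0$-gapped at $E_i$.
3. Elsewhere, use $V$.
4. On the disc of radius $c_1s/3$ about each endpoint of a link of $G_i$, add the seam for $E_i$ and the two materials meeting there.

Make these choices on representatives modulo $\Gamma$, and translate. Then $U$ is $\Gamma$-periodic and $\|U-V\|<\varepsilon$. On each disc, $U$ agrees with a model.

**Proof of (a).** The grid lines cross the sides of the rectangles at angles of at least $\arctan(1/3)$. So there is an absolute $c_2\in(0,1/6)$ with the following property. Any point within $c_2s$ of both $G_i$ and the boundary of a rectangle lies within $c_1s/6$ of an endpoint of a link of $G_i$.

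Let $S_i$ be the $c_2s$-neighbourhood of $G_i$, and take $R$ from Lemma 2.1 for $\eta_1$. For large $L$, a square of side $R$ meeting $S_i$ is of one of two kinds. Either it lies in one of the discs belonging to $G_i$, or it misses all seams and lies in a single rectangle or link region belonging to $G_i$. In both cases $U$ agrees on it with an $(E_i,\eta_1)$-gapped model. By Lemma 2.1(a), $U$ is $(E_i,\eta_1/2)$-gapped on $S_i$.

Given $E$, choose $i$ with $|E-E_i|\le\eta_1/4$. Let the cells be the sets of lattice points in the half-open parallelograms of $G_i$. Put $\eta=\eta_1/8$. Then every $U'$ as in (a) is $(E,\eta)$-gapped on $S_i$. The deleted bonds lie within distance $1$ of $G_i$, so Lemma 2.1(b) gives
$$\|(H_{U'}-H^\circ_{U'})u\|\le C\|(H_{U'}-E)u\|+Ce^{-cL}\|u\| .$$
After adjusting the constants, this implies (6.1).

**Proof of (b).** Each cell is described, and divided into pieces, by a bounded number of half-planes and discs. On each piece, $U$ agrees with $V$ or with a translate of one of finitely many models.

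Half-planes and discs have finite Vapnik–Chervonenkis dimension, so they cut out only $L^{O(1)}$ subsets of a lattice square of side $5L$. The translates of one model have only $O(L)$ different restrictions to such a square. So, up to translation, there are $L^{O(1)}$ pairs consisting of a cell and the potential on it. Each contributes $O(L^2)$ eigenvalues. ∎

## 7. Proof of Theorem 1

Functions on $\Omega$ that factor through $\mathbb Z^2/\Gamma_n$ are the same as $\Gamma_n$-periodic potentials. As $n$ varies, they are dense in $C(\Omega,\mathbb R)$. Fix such a potential $V$, and fix $\varepsilon\in(0,1)$. Since $\bigcap\Gamma_n=\{0\}$, for each large $L$ we can apply Proposition 6.1 with $\Gamma=\Gamma_n$ for all large $n$. Let $U$ be the resulting potential.

### All gaps are open

Fix $\ell\in\mathcal L\cap(0,1)$. Having a gap with label $\ell$ is an open condition on $f$, and $\mathcal L$ is countable. So it suffices to produce such a gap within distance $2\varepsilon$ of $V$.

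Take $n$ so large that $\ell=j/d$, where $d=[\mathbb Z^2:\Gamma]$ and $j$ is an integer. For a $\Gamma$-periodic potential, call the restriction of the operator to $\Gamma$-periodic functions its *torus matrix*. Let $E$ be the $j$-th smallest eigenvalue of the torus matrix of $U$. Let $Q_1,\dots,Q_M$ represent the cells for $E$ modulo $\Gamma$.

For $\Gamma$-periodic $U'$, inequality (6.1) holds in every Floquet fibre, and in particular for the torus matrix. Each fibre of $H^\circ_{U'}$ is unitarily equivalent to the direct sum of the matrices of the cells $Q_1,\dots,Q_M$.

Put $\varsigma=\min(\varepsilon,\eta)/3$. On each $Q_i$, change $U$ by at most $\varsigma$ so that the eigenvalues of that cell are simple and $L^{-5}$-separated. Such a change exists: by Minami's estimate, a uniform random change fails with probability $O\big(L^5(L^2L^{-5})^2\big)=O(1/L)$.

Next add a constant $t_i\in[-2\varsigma,2\varsigma]$ on $Q_i$. Extend all these changes $\Gamma$-periodically.

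Call $t_i$ *safe* if the spectrum of $Q_i$ is at distance at least $L^{-6}$ from $E$. Call it *very safe* if this distance is at least $L^{-5}/2$. The unsafe values form disjoint intervals of length $2L^{-6}$. Very safe values occur in every interval longer than $L^{-5}$.

Let $\nu(t)$ be the number of eigenvalues of the torus matrix below $E$. If all $t_i$ are safe, then (6.1) shows that $E$ is not in the spectrum. The IDS at $E$ is then $\nu(t)/d$.

Start with very safe values $t_i>\varsigma$. The potential is then strictly larger than $U$, so $\nu\le j-1$. Lower the $t_i$ one at a time to very safe values below $-\varsigma$. At the end, the potential is strictly smaller than $U$, so $\nu\ge j$. The count changes only while the moving parameter crosses an unsafe interval.

Each crossing raises $\nu$ by at most one. Otherwise, at the midpoint of that interval, the torus matrix would have two eigenvalues within $L^{-6}$ of $E$. By (6.1) and the min–max principle, the cells together would have two eigenvalues within $O(L^{-6})$ of $E$. This is impossible for large $L$: the moving cell has only one such eigenvalue, and all other cells are very safe.

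So some safe configuration has $\nu=j$. It has a gap with label $\ell$, and it lies within $\varepsilon+3\varsigma\le2\varepsilon$ of $V$. This proves part 1.

### The spectrum has dimension zero

Let $\mathcal O_q$ be the set of $f$ such that, for some $r<1/q$, the set $\Sigma_f$ is covered by at most $r^{-1/q}$ open intervals of length $r$. This set is open.

By (6.1), each $E\in\sigma(H_U)$ is within $e^{-cL/2}$ of an eigenvalue of the corresponding $H_U^\circ$. By Proposition 6.1(b), $\sigma(H_U)$ is therefore covered by $L^C$ open intervals of length $3e^{-cL/2}$. So $U\in\mathcal O_q$ for large $L$, and $\mathcal O_q$ is dense.

For $f\in\bigcap_q\mathcal O_q$, the lower box dimension of $\Sigma_f$ is zero. The IDS is continuous [DS], and $\Sigma_f$ is the support of the density of states measure. So $\Sigma_f$ has no isolated points. This proves part 2.

### The spectrum is singular continuous

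Part 2 excludes absolutely continuous spectrum. To exclude eigenvalues we use the standard category argument of [S]. Let $\mu_{f,\omega}$ be the spectral measure of $H_{f,\omega}$ for the vector $\delta_0$, and put
$$\Psi(f)=\inf_{T>0}\int_\Omega\iint\frac{d\mu_{f,\omega}(E)\,d\mu_{f,\omega}(E')}{1+T|E-E'|}\,d\omega .$$
This is the mean sum of the squared masses of the atoms, and it is upper semicontinuous in $f$. It vanishes at periodic potentials, because an eigenvalue of a periodic operator would be a jump of the IDS. So $\{\Psi=0\}$ is a dense $G_\delta$ set. For $f$ in this set, covariance shows that $H_{f,\omega}$ has no eigenvalues for almost every $\omega$. This proves part 3. ∎

## References

[A] A. Avila, *On the spectrum and Lyapunov exponent of limit periodic Schrödinger operators*, Comm. Math. Phys. 288 (2009).

[ABD] A. Avila, J. Bochi, D. Damanik, *Opening gaps in the spectrum of strictly ergodic Schrödinger operators*, J. Eur. Math. Soc. 14 (2012).

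[AD] A. Avila, D. Damanik, *Pure point spectrum is generic*, arXiv:2606.12121.

[BCR] J. Bochnak, M. Coste, M.-F. Roy, *Real Algebraic Geometry*, Springer, 1998.

[BHS] J. Bellissard, P. Hislop, G. Stolz, *Correlation estimates in the Anderson model*, J. Stat. Phys. 129 (2007).

[DFG] D. Damanik, J. Fillman, A. Gorodetski, *Multidimensional almost-periodic Schrödinger operators with Cantor spectrum*, arXiv:1809.02720.

[DG] D. Damanik, Z. Gan, *Spectral properties of limit-periodic Schrödinger operators*, arXiv:0906.3337.

[DL] D. Damanik, L. Li, *Opening gaps in the spectrum of strictly ergodic Jacobi and CMV matrices*, arXiv:2404.03864.

[DS] F. Delyon, B. Souillard, *Remark on the continuity of the density of states of ergodic finite difference operators*, Comm. Math. Phys. 94 (1984).

[EF] M. Embree, J. Fillman, *Spectra of discrete two-dimensional periodic Schrödinger operators with small potentials*, arXiv:1701.00863.

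[GV] G. M. Graf, A. Vaghi, *A remark on the estimate of a determinant by Minami*, Lett. Math. Phys. 79 (2007).

[HJ] R. Han, S. Jitomirskaya, *Discrete Bethe–Sommerfeld conjecture*, Comm. Math. Phys. 361 (2018).

[HLQZ] B. Helffer, Q. Liu, Y. Qu, Q. Zhou, *Cantor spectrum for multidimensional quasi-periodic Schrödinger operators*, arXiv:2506.03577.

[Ka] T. Kato, *Perturbation Theory for Linear Operators*, Springer, 1976.

[KL] Yu. Karpeshina, Y.-R. Lee, *Spectral properties of a limit-periodic Schrödinger operator in dimension two*, J. Anal. Math. 120 (2013).

[KPS] I. Kachkovskiy, L. Parnovski, R. Shterenberg, *Smooth perturbation theory and generic Cantor spectrum for multi-dimensional monotone quasiperiodic operators*, arXiv:2610.00733.

[Kr] H. Krüger, *Periodic and limit-periodic discrete Schrödinger operators*, arXiv:1108.1584.

[M] N. Minami, *Local fluctuation of the spectrum of a multidimensional Anderson tight binding model*, Comm. Math. Phys. 177 (1996).

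[P] J. Pöschel, *Examples of discrete Schrödinger operators with pure point spectrum*, Comm. Math. Phys. 88 (1983).

[S] B. Simon, *Operators with singular continuous spectrum: I. General operators*, Ann. of Math. 141 (1995).
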